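\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\qed}{\hfill{\rule{7pt}{7pt}}\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\cF}{{\cal F}}
\newcommand{\hO}{\widehat{\cal O}}
\newcommand{\bM}{\overline{\cal M}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sR}{{\mathsf R}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\pd}[1]{\langle #1\rangle}

\begin{document}

\title{Wild ramification and the existence of\\ clean models up to Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth \'etale sheaf on a dense open subscheme of a variety of characteristic $p>0$ becomes clean after a modification followed by Zariski local purely inseparable coverings and toroidal resolution. There is no restriction on the dimension, on the rank or on $p$. We also construct a smooth projective Galois alteration on which all the logarithmic fixed loci are divisors. It gives an unconditional formula for the Euler number in terms of ramification along divisors.
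\end{abstract}

Let $X$ be a variety over an algebraically closed field $k$ of characteristic $p>0$ and let $\cF$ be a smooth sheaf on a dense open subscheme $U$. Suppose first that $X$ is smooth and that the boundary has simple normal crossings. Under two conditions (R) and (C), Saito \cite{S} builds a cycle on the logarithmic cotangent bundle out of the ramification groups \cite{AS1} at the generic points of the boundary, and computes the Euler number with it. Abbes and Saito \cite{AS2} call $\cF$ \emph{clean} if it is \'etale locally a direct sum of such sheaves.

In general a sheaf is clean only outside a closed subset of codimension two. Abbes and Saito express the expectation that a modification always removes this subset \cite[1.14]{AS2}. Kato proved this for sheaves of rank one on surfaces \cite[4.1]{K1}, and we know of no further case in the literature. The corresponding statement for flat connections is the resolution of turning points, due to Kedlaya \cite{Ke} and Mochizuki \cite{Mo}.

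In this paper we prove the expectation in every dimension, rank and characteristic, up to shrinking $U$ and up to purely inseparable coverings. Such coverings do not change the \'etale topos, so they kill no ramification. Theorem \ref{thmA} gives a projective birational morphism $X'\to X$, an open covering $X'=\bigcup X'_j$ and finite purely inseparable coverings $W_j\to X'_j$, such that $W_j$ is toroidal and $\cF$ is clean on every toroidal resolution of $W_j$. The coverings $W_j$ are not claimed to glue, and the literal form of \cite[1.14]{AS2} is not proved here.

Our second result is global. Kato and Saito \cite{KS} compute their Swan class from multiplicities along divisors, provided that the logarithmic fixed loci on a Galois covering are Cartier divisors. In Theorem \ref{thmB} we show that this hypothesis can always be achieved on a smooth projective alteration. This yields the formula (\ref{eqchi}), which by d\'evissage computes the Euler number of any constructible sheaf.

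The proofs go as follows. In \S2 we use de Jong's method \cite{dJ1}, \cite{dJ2} to build an equivariant tower of curves. We choose the marked points over an ${\mathbb F}_p$-vector space in the affine line, a device that goes back to Abhyankar \cite{Ab}. This forces every stabilizer, tame or wild, to act trivially on its stratum. We then pull back each stage of the tower by a high power of the Frobenius of its base. In \S1 we show that, at a point of the limit of all toroidal blow-ups, this makes the quotient toroidal and makes the ramification of each irreducible representation come from a single coordinate. In that coordinate it is given by Herbrand's classical computation. A compactness argument in \S3 concludes the proof.

Fibrations in curves over a perfected base are also the main tool in Temkin's inseparable local uniformization \cite{Te}, and our averaging by roots of an element of trace one is the argument of Ax, Sen and Tate. For the constant sheaf, Corollary \ref{corval} gives back Temkin's theorem over $k$. We use neither that theorem nor the recent work on resolution in large characteristic reported in \cite{PS}.

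\tableofcontents

\section*{Notation}

The field $k$ is algebraically closed of characteristic $p>0$. A variety is an integral separated scheme of finite type over $k$. We fix a finite field $\Lambda$ of characteristic $\ell\ne p$ containing a primitive $p$-th root of $1$. A smooth sheaf is a locally constant constructible sheaf of $\Lambda$-modules. An $\ell$-adic sheaf is treated through its reduction modulo $\ell$.

A pair $(X,U)$ is \emph{toroidal} if it is \'etale locally isomorphic to a normal toric variety with its torus. Equivalently, it is log smooth over $k$. A \emph{monomial} is a local section of ${\cal O}_X$ that is invertible on $U$. We write $\bM_x$ for the monoid of monomials of $\hO_{X,x}$ modulo units. The pair is an \emph{snc pair} if $X$ is smooth and $X\setminus U$ has simple normal crossings. A \emph{log modification} is a projective morphism that is \'etale locally the normalized blow-up of a non-zero ideal generated by monomials.

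We use the following standard facts (\cite{K2}, \cite{Ni}, \cite[Exp.~VIII]{ILO}). A pair is toroidal near a closed point if this holds for the completed local ring. A log modification is log \'etale. If a finite group acts on a toroidal pair, some equivariant log modification is an snc pair. A non-zero ideal generated by monomials in a completed local ring becomes invertible on some equivariant log modification.

\section{Ramification over toric rings}

This section is local. In \S1.1 we introduce the rings that appear in the limit of all log modifications, and a local form of cleanliness. The main local result is stated in \S1.2 and proved in \S1.3.

\subsection{Toric rings and polydiscs}

Let $\Gamma$ be a totally ordered free abelian group of finite rank $r$. A \emph{cone} is a finitely generated saturated submonoid $Q\subset\Gamma_{\ge0}$ generating $\Gamma$. A \emph{toric ring} of dimension $r+s$ with group $\Gamma$ is a ring
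$$R=\bigcup_QR_Q,\qquad R_Q=k[[Q]][[u_1,\ldots,u_s]].$$
It is a normal henselian local ring, with maximal ideal $\fm$. A monomial is the product of a unit and of some $t^\gamma$ with $\gamma\ge0$. Let $R^\circ$ be the ring obtained by inverting the monomials. Its units are the quotients of monomials, and they have values under a map $v:R^{\circ\times}\to\Gamma$. Of two monomials, one divides the other.

For a convex subgroup $\Delta\subset\Gamma$, let $\fp_\Delta$ be the ideal generated by the monomials with value outside $\Delta$. The quotient $R/\fp_\Delta$ is toric with group $\Delta$. The $\fp_\Delta$ are all the proper radical ideals generated by monomials, including $\fp_\Gamma=0$. We have
\begin{equation}\label{eqdiv}
a\,\fp_\Delta=\fp_\Delta\quad\text{for every monomial $a$ with }v(a)\in\Delta.
\end{equation}
We put $\fn=\fp_0$.

A system of \emph{coordinates} consists of $r$ \emph{multiplicative} elements of $R^{\circ\times}$ whose values form a basis of $\Gamma$, and $s$ \emph{additive} elements of $\fm$ that give regular parameters of $R/\fn$. Any such system presents $R$ as above, with the same $R_Q$ for large $Q$. Automorphisms are always given by a change of coordinates. A finite group of automorphisms acts trivially on the ordered group $\Gamma$.

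\begin{lm}\label{lmdeg}
Take $r$ elements of $R^{\circ\times}$ whose values generate a subgroup $\Gamma'$ of finite index $e$, and $s$ elements of $\fm$ generating an ideal of finite colength $f$ in $R/\fn$.

1. They are coordinates of a toric subring $A$ with group $\Gamma'$. For large $Q$, the ring $R_Q$ is finite of degree $ef$ over $A_{Q\cap\Gamma'}$.

2. If they are fixed by a group $G$ of $ef$ automorphisms, then $A_{Q\cap\Gamma'}=R_Q^G$ for large $Q$, and $A=R^G$.
\end{lm}

\pf Put $Q'=Q\cap\Gamma'$. For large $Q$, substitution defines a local map $A_{Q'}\to R_Q$. It is finite by Nakayama's lemma, and injective since the dimensions agree. Localize at the prime $I$ generated by $Q'\setminus\{0\}$. Then $R_Q$ becomes local and the residue extension has degree $f$. The multiplicities of $I$ in the two local rings are the volumes of the region under one Newton polyhedron, normalized by $\Gamma'$ and by $\Gamma$. Their ratio is $e$, so the degree is $ef$. Assertion 2 follows since $A_{Q'}$ is normal.
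\qed

When we say that $R^G$ is toric, we mean that we are in the situation of assertion 2.

For an additive coordinate $x$ we put $x\oplus\delta=x+\delta$ and $\omega(x)=dx$. For a multiplicative one we put $x\oplus\delta=x(1+\delta)$ and $\omega(x)=d\log x$. Let $A\subset B$ be toric rings with coordinates $(x_i)$ and $(y_j)$. The substitution $y_j\mapsto y_j\oplus\delta_j$ sends $x_i$ to $x_i\oplus\varphi_i(\delta)$, where $\varphi_i\in B_Q[[\delta]]$ for large $Q$ and $\varphi_i(0)=0$. We call $\varphi$ the \emph{Taylor series}. Its linear part is the \emph{Jacobian matrix}, which expresses the $\omega(x_i)$ in terms of the $\omega(y_j)$.

Let $R_Q\pd\xi$ be the completion of $R_Q[\xi_1,\ldots,\xi_m]$ with respect to the maximal ideal of $R_Q$. The union $R\pd\xi$ of these rings is a normal domain. It is henselian along $\fm R\pd\xi$, with quotient $k[\xi]$. We put $R\pd\xi^\circ=R\pd\xi\otimes_RR^\circ$. Let $A\subset R$ be a toric subring with coordinates $x_1,\ldots,x_m$ and let $\rho=(\rho_1,\ldots,\rho_m)$ be monomials in $\fm$. We define
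$$\iota_\rho:A\to R\pd\xi,\qquad x_i\mapsto x_i\oplus\rho_i\xi_i.$$

\begin{df}
A smooth sheaf $M$ on $\Spec A^\circ$ is \emph{pure of radius} $\rho$ if its pull-back $\iota_\rho^*M$ to $\Spec R\pd\xi^\circ$ extends to a smooth sheaf on $\Spec R\pd\xi$ without non-zero global sections.
\end{df}

The extension has the same sections over $R\pd\xi^\circ$, over $R\pd\xi$ and over the closed fiber ${\mathbf A}^m_k$. A single monomial $\rho$ stands for the radius $(\rho,\ldots,\rho)$.

\begin{lm}\label{lmdisc}
Let $A\subset B$ be toric subrings of $R$ of dimension $m$, with radii $\rho$ and $\tau$ and Taylor series $\varphi$. Assume that
$$\psi_i(\eta)=\varphi_i(\tau_1\eta_1,\ldots,\tau_m\eta_m)/\rho_i$$
lies in $R\pd\eta$ for every $i$, and that $\psi$ modulo $\fm$ is a finite \'etale endomorphism of ${\mathbf A}^m_k$. Then $\xi_i\mapsto\psi_i$ is a finite \'etale map $R\pd\xi\to R\pd\eta$ of the same degree, compatible with $\iota_\rho$ and $\iota_\tau$.
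\end{lm}

\pf For large $Q$ we have a map of complete flat $R_Q$-algebras which is finite \'etale modulo the maximal ideal. The compatibility is the definition of $\varphi$.
\qed

In particular, if the Jacobian matrix is invertible, then purity for a single monomial $\rho$ is the same over $A$ and over $B$. Thus it does not depend on the coordinates.

\subsection{Triangular actions}

An ordered system of coordinates $z_1,\ldots,z_d$ of $R$ is \emph{adapted} if every convex subgroup of $\Gamma$ is generated by the values $v(z_i)$ that it contains. We fix such a system. Let $R_i$ be the toric subring with coordinates $z_1,\ldots,z_i$.

\begin{df}
A faithful action of a finite $p$-group $P$ on $R$ is \emph{triangular} if it preserves every $R_i$ and if, for every $h\in P$ and every $i$, the radical of the ideal of $R_i$ generated by $(h-1)R_i$ is generated by monomials. The zero ideal is allowed.
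\end{df}

For a triangular action, the image of $P$ in ${\rm Aut}(R_i)$ acts freely on $\Spec R_i^\circ$. In particular a $\Lambda[P]$-module defines a smooth sheaf on $\Spec (R^\circ)^P$.

For integers $n_1\ge\cdots\ge n_d\ge0$, the \emph{twist} $R^{(n)}$ is the toric ring with the adapted coordinates $z_i^{1/p^{n_i}}$. It contains $R_i^{1/p^{n_i}}$ for every $i$. Hence an action preserving the $R_i$ extends to $R^{(n)}$, and a triangular action remains triangular. We say that a property holds \emph{for large twists} if it holds for $R^{(n)}$ whenever all the differences $n_i-n_{i+1}$ are large enough. To prove such a property, we may first replace $R$ by any twist with $n_d=0$.

\begin{pr}\label{prloc}
Let $P$ act triangularly on $R$. For large twists, the following hold.

1. The ring $A=R^P$ is toric.

2. The Jacobian matrix of $A\subset R$ is the product $\Theta\cdot{\rm diag}(a_1,\ldots,a_d)$ of an invertible matrix and a diagonal matrix of monomials.

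3. Every non-trivial irreducible $\Lambda[P]$-module is pure of radius $\rho$ for some monomial $\rho\in\fm$.
\end{pr}

\begin{cor}\label{corloc}
Let a finite group $G$ act faithfully on $R$, preserving the $R_i$ and acting trivially on $R/\fn$. Let $P$ be the kernel of the map $G\to{\rm Hom}(\Gamma,k^\times)$ given by $g(a)/a$ modulo $\fm$. Then $P$ is a $p$-group. Assume that it acts triangularly.

Then, for large twists, the ring $R^G$ is toric, and every finite $\Lambda[G]$-module $M$ is a direct sum $M^P\oplus\bigoplus_\rho M_\rho$, where $\rho$ runs over finitely many monomials and $M_\rho$ is pure of radius $\rho$.
\end{cor}

\pf By averaging, an element of $P$ of order prime to $p$ fixes a system of coordinates. Hence $P$ is a $p$-group.

The quotient $G/P$ is abelian of order prime to $p$ and acts on $A=R^P$. By averaging, we may assume that the additive coordinates of $A$ are invariant and that the multiplicative ones are eigenvectors. The group $\Gamma_A$ of $A$ has $p$-power index in $\Gamma$, so $G/P$ embeds in ${\rm Hom}(\Gamma_A,k^\times)$. By Lemma \ref{lmdeg}, the ring $R^G$ is toric. The Jacobian matrix of $R^G\subset A$ is invertible, so purity may be tested over $A$.

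The group $G$ preserves $A$ and each ideal $\rho R$. Hence the $G$-conjugates of a $\Lambda[P]$-module pure of radius $\rho$ are pure of radius $\rho$. It remains to group the $P$-isotypic components of $M$ into $G$-orbits.
\qed

\subsection{Proof of Proposition \ref{prloc}}

We use induction on the rank of $\Gamma$. If $\Gamma=0$, then $P=1$. Otherwise, let $\Delta$ be the largest proper convex subgroup and put $\fp=\fp_\Delta$. Choose an order preserving homomorphism $\lambda:\Gamma\otimes{\mathbb Q}\to{\mathbb R}$ with kernel $\Delta\otimes{\mathbb Q}$, and write $\lambda(a)$ for $\lambda(v(a))$. The ideal $\fp$ is generated by the monomials with $\lambda>0$. We use the same letter for the corresponding ideal of toric subrings and of twists. We write $a\equiv b$ if $a=b\oplus\delta$ with $\delta\in\fp$.

Let $N\subset P$ be the kernel of the action on $R/\fp$. For $h\in N$ we have $h(a)\equiv a$, both additively for $a\in R$ and multiplicatively for $a\in R^{\circ\times}$. Indeed, $h\mapsto h(a)/a$ is a homomorphism from $N$ to $(R/\fp)^\times$, and this group has no $p$-torsion. Let $N_i\subset N$ be the kernel of the action on $R_i$ and put $e_i=[N_{i-1}:N_i]$.

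\medskip\noindent{\it Step 1. The invariants of $N$.}
Put $w_i=\prod_{h\in N_{i-1}/N_i}h(z_i)$. Then $w_i\equiv z_i^{e_i}$, and $h(w_i)=w_i\oplus\delta_h$ with $\delta_h\in\fp\cap R_i$ for $h\in N$. Since $N/N_{i-1}$ acts freely on $\Spec R_{i-1}^\circ$, there is an element $a\in R_{i-1}^\circ$ of trace $1$. For a power $q$ of $p$, the element
$$\sum_{h\in N/N_{i-1}}h(a^{1/q}w_i)=w_i\oplus\sum_hh(a)^{1/q}\delta_h$$
is $N$-invariant. Let $b$ be a monomial clearing the denominators of the $h(a)$. The number $\lambda(b)/q$ tends to $0$, so the last sum lies in $\fp$ for large $q$. After replacing $R$ by a twist, we therefore have $N$-invariant elements
$$x_i\in R_i^\circ,\qquad x_i\equiv z_i^{e_i}.$$

By Lemma \ref{lmdeg}, $B_i=R_i^N$ is toric with the adapted coordinates $x_1,\ldots,x_i$. Put $B=B_d$. The same lemma gives $(R^{(n)})^N=B^{(n)}$ for every $n$. After one more twist, $x_i$ involves $z_1,\ldots,z_{i-1}$ only through their $p$-th powers. Then
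\begin{equation}\label{eqJ}
\omega(x_i)=J_i\,\omega(z_i).
\end{equation}
Each $J_i$ is a monomial, because $R^\circ$ is \'etale over $B^\circ$. A further twist replaces $x_i$ and $J_i$ by their $p^{n_i}$-th roots.

The group $\bar P=P/N$ acts triangularly on $B$. Indeed, the fixed locus of an element on $\Spec B_i$ is the union of the images of the fixed loci of its lifts. The ring $\bar R=R/\fp$ is purely inseparable over $\bar B=B/\fp$. Hence $\bar P$ acts faithfully on $\bar B$, and this action is again triangular.

We call an index $i$ \emph{outer} if $x_i$ is multiplicative and $\lambda(x_i)\ne0$. The other $x_i$ are adapted coordinates of $\bar B$, and large twists of $B$ induce large twists of $\bar B$. Thus the induction hypothesis applies to $\bar A=\bar B^{\bar P}\subset\bar B$.

\medskip\noindent{\it Step 2. Proof of assertions 1 and 2.}
Let $i$ be outer. Then $B_i/\fp=B_{i-1}/\fp$, so that
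$$\prod_{h\in\bar P}h(x_i)\equiv u\,x_i^{|\bar P|}$$
for a unit $u$ of $B_{i-1}$. The element $x_i'=u^{1/|\bar P|}x_i$ satisfies $h(x_i')\equiv x_i'$ for all $h\in\bar P$. In a large twist, the corresponding root of $u^{1/|\bar P|}$ exists and is a $p$-th power. So for large twists we have an element $x_i'\in B^\times x_i$ that is invariant up to $\equiv$ and satisfies $\omega(x_i')=\omega(x_i)$.

Let $S$ be the set of monomials with $\lambda=0$. The fixed locus of an element $h\ne1$ of $\bar P$ is defined by monomials and does not contain $\Spec\bar B$. Hence $\bar P$ acts freely on $\Spec S^{-1}B$. Choose $a\in S^{-1}B$ of trace $1$. If $h(y)\equiv y$ for all $h\in\bar P$, then ${\rm Tr}(ay)$ is invariant, and ${\rm Tr}(ay)\equiv y$ by (\ref{eqdiv}).

We apply this to the $x_i'$ and to lifts of the coordinates of $\bar A$, and obtain invariants $y_1,\ldots,y_d$. The numbers $e$ and $f$ of Lemma \ref{lmdeg} for this family in $B$ are those of $\bar A\subset\bar B$. Their product is $|\bar P|$. Hence $A=B^{\bar P}$ is toric with coordinates $y_i$, and $A/\fp=\bar A$.

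The derivations dual to the $\omega(x_i)$ preserve $\fp$, and those with outer index induce zero on $\bar B$. Hence the Jacobian matrix of $A\subset B$ modulo $\fp$ is the direct sum of an identity matrix and of the Jacobian matrix of $\bar A\subset\bar B$. By induction and (\ref{eqdiv}), the Jacobian matrix of $A\subset B$ has the form
\begin{equation}\label{eqJ2}
\Theta\cdot{\rm diag}(J_1',\ldots,J_d'),\qquad \Theta\in GL_d(B),\quad J_i'\in S.
\end{equation}
Together with (\ref{eqJ}), this proves assertion 2.

\medskip\noindent{\it Step 3. Modules on which $N$ acts trivially.}
Let $M$ be a non-trivial irreducible $\Lambda[\bar P]$-module. By induction it is pure over $\bar A$, of a radius that we lift to a monomial $\rho\in S$. It defines a smooth sheaf on $\Spec S^{-1}A$, so $\iota_\rho^*M$ is smooth on $\Spec S^{-1}R\pd\xi$. Modulo $\fp$, the map $\iota_\rho$ is the corresponding map for $\bar A$, with unused variables for the outer indices. Thus the restriction of $\iota_\rho^*M$ to $\bar R\pd\xi^\circ$ extends to a smooth sheaf $\bar{\cal G}$ on $\Spec\bar R\pd\xi$ without non-zero sections.

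By (\ref{eqdiv}), $\fp R\pd\xi$ is an ideal both of $R\pd\xi$ and of $S^{-1}R\pd\xi$. The first pair is henselian. So is the second, since this property depends only on the ideal as a ring without unit. For a henselian pair, reduction is an equivalence on finite \'etale coverings \cite[Tags 09XI, 09ZS]{St}. Hence $\bar{\cal G}$ lifts to $\Spec R\pd\xi$ and the lift extends $\iota_\rho^*M$. So $M$ is pure of radius $\rho$.

\medskip\noindent{\it Step 4. Modules on which $N$ acts non-trivially.}
Let $M$ be such an irreducible $\Lambda[P]$-module. Let $j$ be the largest index such that $N_{j-1}$ acts non-trivially on $M$. Let $K\supset N_j$ be the kernel of this action and put $\Xi=N_{j-1}/K$. By Lemma \ref{lmdeg}, the $P$-stable ring $C=R_j^K$ has the coordinates $z_1,\ldots,z_{j-1}$ and $z=\prod_{h\in K/N_j}h(z_j)$. We have $x_j\equiv z^{|\Xi|}$.

For $h\in\Xi$, write $h(z)=z\oplus c_h$ with $c_h\in\fp$. By Taylor expansion, $c_hC$ is the ideal generated by all $h(f)-f$ for $f\in C$ and all $h(a)/a-1$ for $a\in C^{\circ\times}$. Since $\Xi$ acts freely on $\Spec C^\circ$, the element $c_h$ is a monomial for $h\neq1$. By the above description, its value is invariant under conjugation of $h$ by $P$.

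Let $c$ be one of the $c_h$, $h\ne1$, of largest value. Put $\Xi_0=\{h\mid c\text{ divides }c_h\}$. The relation $z\oplus c_{gh}=(z\oplus c_g)\oplus g(c_h)$ shows that $\Xi_0$ is a subgroup and that $h\mapsto c_h/c$ modulo $\fm$ embeds it in the additive group of $k$. This subgroup is non-trivial and is normalized by $P$. Since $M$ is irreducible, we have $M^{\Xi_0}=0$.

Let $\varphi$ be the Taylor series of $B_j\subset C$. The series $\varphi_j(0,\ldots,0,\delta)$ is congruent to $\delta^{|\Xi|}$ modulo $\fm$. It vanishes at the distinct elements $c_h$, because $x_j$ is invariant. By Weierstrass preparation,
\begin{equation}\label{eqW}
\varphi_j(0,\ldots,0,\delta)={\rm unit}\cdot\prod_{h\in\Xi}(\delta-c_h).
\end{equation}

Put $\rho_M=c\prod_{h\ne1}c_h$ and $\lambda_0=\lambda(\rho_M)>0$. A twist divides $\lambda_0$ by $p^{n_j}$ and $\lambda(J_i)$ by $p^{n_i}$. Hence, for large twists, we have $\lambda(J_i)\le\lambda_0/4$ for all $i<j$. Moreover, the expansion of $x_j$ in the coordinates of $C$ then involves $z_1,\ldots,z_{j-1}$ only through their $p$-th powers. This gives
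\begin{equation}\label{eqerr}
\varphi_j(\delta_1,\ldots,\delta_j)-\varphi_j(0,\ldots,0,\delta_j)\in(\delta_1^p,\ldots,\delta_{j-1}^p).
\end{equation}

We put $\rho=\rho_MJ_j'$ and $\rho_i=\rho/J_i'$ for $1\le i\le d$. Then $\rho_j=\rho_M$ and $\lambda(\rho_i)=\lambda_0$. We apply Lemma \ref{lmdisc} to $B_j\subset C$, with the radii $(\rho_1,\ldots,\rho_j)$ and
$$\tau=(\rho_1/J_1,\ldots,\rho_{j-1}/J_{j-1},\,c).$$
A product of two or more of $\tau_1,\ldots,\tau_{j-1}$ has $\lambda\ge\frac32\lambda_0>\lambda_0$. For $i<j$, the series $\varphi_i$ involves only $\delta_1,\ldots,\delta_i$. Hence (\ref{eqJ}), (\ref{eqW}) and (\ref{eqerr}) give, modulo $\fm$,
$$\psi_i=\eta_i\quad(i<j),\qquad\psi_j=\varepsilon\prod_{h\in\Xi_0}(\eta_j-c_h/c),\quad\varepsilon\in k^\times.$$
The last polynomial is additive and separable. So we obtain a finite \'etale map $R\pd{\xi_1,\ldots,\xi_j}\to R\pd{\eta_1,\ldots,\eta_j}$.

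The $N$-module $M$ defines a sheaf on $\Spec B_j^\circ$ that is constant over $C^\circ$. Its pull-back to $R\pd\xi^\circ$ is therefore trivialized by the above covering, and extends to a smooth sheaf on $\Spec R\pd\xi$.

A section of this sheaf is an equivariant locally constant function, with values in $M$, on the $N/K$-torsor $\Spec(C\otimes_{B_j}R\pd\xi^\circ)$. It is constant on the image of the connected scheme $\Spec R\pd\eta^\circ$. For $h\in\Xi_0$, the point $\eta=(0,\ldots,0,c_h/c)$ lies over $\xi=0$ and induces the map $h:C\to R$. Thus the image contains an orbit of $\Xi_0$. The value of the section lies in $M^{\Xi_0}=0$, and the section vanishes. Adding the unused variables $\xi_{j+1},\ldots,\xi_d$, we find that $M$ is pure of radius $(\rho_1,\ldots,\rho_d)$ over $B$.

Finally we apply Lemma \ref{lmdisc} to $A\subset B$, with the radii $\rho$ and $(\rho_i)$. By (\ref{eqJ2}), we have $\psi=\Theta\eta$ modulo $\fm$. The two polydiscs are isomorphic, and $M$ is pure of radius $\rho$ over $A$. There are only finitely many $M$, so the proof is complete.
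\qed

\section{Towers of curves}

In \S2.1 we introduce a condition on group actions on toroidal pairs. In \S2.2 we construct alterations that satisfy it. In \S2.3 we show that their local rings are of the kind studied in \S1.

\subsection{Neat actions}

The following is Gabber's notion of a very tame action \cite[Exp.~VI]{ILO}, without the condition on the orders of the stabilizers.

\begin{df}
A faithful action of a finite group $G$ on a connected toroidal pair $(Y,V)$ is \emph{neat} if, for every closed point $y$, the stabilizer $G_y$ acts trivially on $\bM_y$ and on the completion at $y$ of the stratum through $y$.
\end{df}

For a neat action, the fixed locus of every element is a union of strata. In particular $G$ acts freely on $V$.

\begin{lm}
A neat action remains neat on an equivariant log modification.
\end{lm}

\pf Let $y'$ be a closed point above $y$ and let $\sigma\in G_{y'}$. The group $\bM_{y'}^{\rm gp}$ is a quotient of $\bM_y^{\rm gp}$, so $\sigma$ acts trivially on it. Coordinates on the stratum of $y'$ are given by those on the stratum of $y$ and by functions $a-a(y')$, where $a$ is a quotient of monomials at $y$ that becomes a unit at $y'$. Since $\sigma$ acts trivially on the stratum of $y$, the restriction of $\sigma(a)/a$ to it is a root of unity. Evaluating at $y'$, we see that this root is $1$.
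\qed

Let $(Y_\alpha)$ be the cofiltered system of all equivariant log modifications of $Y$. Its limit is Kato's valuative log space. A \emph{valuative point} ${\mathbf y}$ is a compatible system of closed points $y_\alpha\in Y_\alpha$.

The rank of $\bM_{y_\alpha}^{\rm gp}$ does not increase with $\alpha$. Once it is constant, this group $\Gamma$ and the completed stratum no longer change. Any two monomials eventually become comparable. Hence the $\bM_{y_\alpha}$ are cofinal among the cones for a total order on $\Gamma$, and $R_{\mathbf y}=\varinjlim\hO_{Y_\alpha,y_\alpha}$ is a toric ring. For large $\alpha$, the stabilizer of $y_\alpha$ is the stabilizer $G_{\mathbf y}$ of ${\mathbf y}$.

\begin{lm}\label{lmcpt}
Let $O_\alpha\subset Y_\alpha$ be open subsets such that $O_\beta$ contains the inverse image of $O_\alpha$ for $\beta\ge\alpha$. Assume that every valuative point satisfies $y_\alpha\in O_\alpha$ for some $\alpha$. Then $O_\alpha=Y_\alpha$ for some $\alpha$.
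\end{lm}

\pf Otherwise the limit of the closed subsets $Y_\alpha\setminus O_\alpha$ is a non-empty spectral space, and has a closed point. The transition maps are proper, so its projections are closed points. This contradicts the assumption.
\qed

\subsection{Construction of towers}

Let $x_1,\ldots,x_d$ be indeterminates and put $k_i=k(x_1,\ldots,x_i)$. All the fields below lie in one algebraic closure of $k_d$.

\begin{df}
A \emph{tower} of height $d$ consists of finite normal extensions $L_i$ of $k_i$ with $k=L_0\subset L_1\subset\cdots\subset L_d$, and of projective toroidal pairs $(Y_i,V_i)$ with function fields $L_i$, satisfying the following conditions.

{\rm (1)} The group $G_i={\rm Aut}(L_i/k_i)$ acts neatly on $(Y_i,V_i)$.

{\rm (2)} The inclusion $L_{i-1}\subset L_i$ defines a log smooth morphism $Y_i\to Y_{i-1}$ with geometrically connected generic fiber.

{\rm (3)} The functions $x_1,\ldots,x_i$ define a quasi-finite morphism $V_i\to{\mathbf A}^i_k$.
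\end{df}

\begin{pr}\label{prtower}
Let $L$ be a finite extension of $k_d$ and let $\Phi\subset L^\times$ be a finite subset. Then there is a tower such that $L\subset L_d$ and such that the elements of $\Phi$ are invertible on $V_d$.
\end{pr}

We will use the set $\Phi$ in the following way. Let $X$ be a projective variety whose function field lies in $L$, and let $U\subset X$ be a dense open subscheme. Choose a projective embedding with non-zero coordinates $T_j$ such that $T_0$ vanishes on $X\setminus U$, and put the $T_j/T_0$ in $\Phi$. After an equivariant log modification of $Y_d$, we obtain a morphism
\begin{equation}\label{eqmap}
Y_d\to X\quad\text{sending $V_d$ into }U.
\end{equation}

\pf We use induction on $d$, and may assume that $L$ is normal over $k_d$. Let $E$ be the algebraic closure of $k_{d-1}$ and let $C$ be the smooth projective curve over $E$ with function field $LE$. Put $G^\circ={\rm Aut}(LE/E(x_d))$. Then $C/G^\circ$ is the projective line with coordinate $x=x_d^{1/q}$ for some power $q$ of $p$.

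We consider non-zero finite ${\mathbb F}_p$-subspaces $\sA\subset E$ that are stable under ${\rm Aut}(E/k_{d-1})$. We mark on $C$ the points above $\sA\cup\{\infty\}$. We always take $\sA$ so large that the zeros and poles of the elements of $\Phi$, and the points with non-trivial stabilizer in $G^\circ$, are marked.

By the properness of the moduli of stable pointed curves (\cite{Kn}, \cite[2.24]{dJ1}), there is a normal projective variety $S$ with the following properties. Its function field is finite over $k_{d-1}$. The curve $C$, the group $G^\circ$, the function $x$ and the marks are defined over this field. The marked curve extends to a stable pointed curve $Y\to S$. We are free to replace $S$ by a normal projective alteration. The group $G^\circ$ acts on $Y$, and we put $T=Y/G^\circ$.

\medskip\noindent{\it Step 1. The action of $G^\circ$.}
Let $g\in G^\circ$, $g\ne1$, fix an unmarked closed point $y$ above $s\in S$. We claim that $g$ acts trivially on the component of $Y_s$ through $y$ if $y$ is a smooth point, and does not exchange the branches if $y$ is a node.

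Write $\hO_{Y,y}$ as $\hO_{S,s}[[u]]$ or as $\hO_{S,s}[[u,w]]/(uw-\pi)$ with $\pi\neq0$. If the claim fails, then $g(u)-u$ vanishes at $y$ and is non-zero on each branch of the fiber. Its zero scheme is then finite and flat over $\hO_{S,s}$. A generic point of this scheme is a fixed point of $g$ on the generic fiber, since $w=\pi/u$ there. That point is marked, so it cannot specialize to $y$. The claim follows.

Consequently $T\to S$ is a semi-stable curve of genus $0$, with local coordinates the norms of $u$ and $w$ \cite[4.2]{dJ2}. Smooth points map to smooth points and nodes map to nodes. The points of $\sA\cup\{\infty\}$ extend to disjoint sections of the smooth locus of $T$, which we also call marks.

\medskip\noindent{\it Step 2. The choice of $\sA$.}
We show that $\sA$ can be chosen so that
\begin{itemize}
\item[$(*)$] every component of a closed fiber of $T$ that has only one node carries a mark.
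\end{itemize}
Start with any $\sA^0$ as above, and the corresponding $Y^0\to T^0\to S^0$. \'Etale locally on $S^0$, there are sections of the smooth locus of $T^0$ that meet every component of every fiber. Indeed, this says that their sum is relatively ample, which is an open condition. Finitely many \'etale neighborhoods cover $S^0$. Let $\sA$ contain $\sA^0$ and all the conjugates of the finite $x$-coordinates of these sections, and take $S$ over $S^0$.

We have an equivariant stabilization map $Y\to Y^0\times_{S^0}S$. It induces a birational map $T\to T^0\times_{S^0}S$, which has connected fibers. Suppose that $\bar Z$ is a component of $T_s$ with one node and no mark. The other components form a tree $T'$ containing all the marks.

Assume first that $\bar Z$ maps onto a component $\bar Z^0$ of $T^0_s$. By connectedness of the fibers, the image of $T'$ meets $\bar Z^0$ in a single point. By the choice of $\sA$, this is a smooth point of $T^0_s$. Hence $T'$ is contracted to it. This is impossible, since the marks in $\sA^0$ remain distinct on $T^0_s$.

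Assume next that $\bar Z$ is contracted. Then a component $Z$ of $Y_s$ above $\bar Z$ is contracted in $Y^0_s$. The stabilization contracts trees of smooth rational curves, each of which meets the rest of the fiber in one or two points. Since $Z$ is rational and has no mark, it has at least three nodes. One or two of them lead to a component that is not contracted, and the others do not. But all of them lie over the node of $\bar Z$, so they are conjugate under the stabilizer of $Z$ in $G^\circ$. This contradiction proves $(*)$.

\medskip\noindent{\it Step 3. The tower.}
Let $S^\circ\subset S$ be a dense open subscheme over which $Y$ is smooth and over which $x$ and the elements of $\Phi$ are invertible outside the marks. By induction and (\ref{eqmap}), we have a tower of height $d-1$ and a map $Y_{d-1}\to S$ sending $V_{d-1}$ into $S^\circ$. We replace $S$ by $Y_{d-1}$ and put $Y_d=Y$. Let $V_d$ be the complement of the marks in the inverse image of $V_{d-1}$.

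The function field is $L_d=LL_{d-1}$. A stable pointed curve is log smooth, so $(Y_d,V_d)$ is toroidal and condition (2) holds. Condition (3) holds because $x$ has a pole along some marks. The group $G=G_d$ fixes $x$ and preserves $\sA$. Hence it acts on the stable model $Y$ and on $T$.

\medskip\noindent{\it Step 4. Neatness.}
Let $g\in G$ fix a closed point $y$ above $s$. By induction, $g$ acts trivially on $\bM_s$ and on the stratum of $s$. Suppose that $y$ is a mark or a node. Then its stratum is \'etale over that of $s$. In the case of a node, $g$ does not exchange the branches, since it fixes the mark $\infty$ on the tree $T_s$. So in both cases $g$ acts trivially on $\bM_y$ and on the stratum.

Suppose now that $y$ is an unmarked smooth point, so that $\bM_y=\bM_s$. Let $Z$ be the component of $Y_s$ through $y$ and let $\bar Z$ be its image in $T_s$. By $(*)$, the component $\bar Z$ has at least two special points, and each of them is a mark or leads to a mark. One leads to $\infty$. Let another one lead to $a\in\sA$.

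Choose a section over $\hO_{S,s}$ through a non-special point of $\bar Z$, and write its $x$-coordinate as $a+b$. Then $(x-a)/b$ is the stabilization map to ${\mathbf P}^1$ for these three sections. It identifies $\bar Z$ with ${\mathbf P}^1_k$. The special points of $\bar Z$ become the specializations of the marks, namely $\infty$ and the elements of
$$\bar\sA=\text{the image of }(b^{-1}\sA)\cap\hO_{S,s}\text{ in }k.$$
This set is an ${\mathbb F}_p$-subspace of $k$.

The element $g$ acts on $\bar Z$ by an affine map of finite order. This map preserves $\bar\sA$ and fixes the image of $y$, which lies in $k\setminus\bar\sA$. If it were not the identity, it would be a homothety of order prime to $p$. Its center would then be the average of the orbit of $0$, which lies in $\bar\sA$. Hence $g$ acts trivially on $\bar Z$.

Since $T=Y/G^\circ$, the stabilizer of $Z$ in $G^\circ$ surjects onto ${\rm Aut}(k(Z)/k(\bar Z))$. So $g$ acts on $Z$ as an element of $G^\circ$ fixing $y$. By Step 1 it acts trivially on $Z$.

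Over the completed stratum of $s$, all the nodes of $Y_s$ persist. Hence the normalization of $Z$ with its special points extends to a smooth stable pointed curve over this stratum, on which $g$ is a relative automorphism. The automorphism scheme of a stable pointed curve is unramified. Therefore $g$ acts trivially on this family, and hence on the stratum of $y$.
\qed

\subsection{Frobenius twists}

We fix a tower and write $Y=Y_d$, $V=V_d$ and $G=G_d$. For $n_1\ge\cdots\ge n_d\ge0$, let $L_i^{(n)}$ be the composite of the fields $L_j^{1/p^{n_j}}$ for $j\le i$. Let $Y_i^{(n)}$ be the normalization of $Y_i$ in $L_i^{(n)}$. Then
\begin{equation}\label{eqfs}
Y_i^{(n)}=Y_i^{1/p^{n_i}}\times_{Y_{i-1}^{1/p^{n_i}}}Y_{i-1}^{(n)}
\end{equation}
in the category of fine and saturated log schemes. Indeed, by induction the right hand side is log smooth over $k$, and hence normal. It is finite over $Y_i$ and has the required function field.

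The map $Y_i^{(n)}\to Y_i$ is a universal homeomorphism. It preserves the strata and is of finite index on each $\bM^{\rm gp}$. Hence the $Y_i^{(n)}$ again form a tower, with the same groups. The normalizations $Y_\alpha^{(n)}$ of the $Y_\alpha$ are cofinal among the equivariant log modifications of $Y^{(n)}$. So we may identify the valuative points of $Y$ and of $Y^{(n)}$. We write $R_{\mathbf y}^{(n)}$ for the toric ring of $Y^{(n)}$ at ${\mathbf y}$.

Let $R_0$ be a toric ring with group $\Gamma$, and let $\widetilde\Gamma\supset\Gamma$ be a lattice containing it with index prime to $p$. The \emph{Kummer extension} with group $\widetilde\Gamma$ is obtained by adjoining all the roots of monomials, of order prime to $p$, whose values lie in $\widetilde\Gamma$. It is a Galois extension, and automorphisms of $R_0$ of finite order lift to it.

\begin{lm}\label{lmstr}
Let ${\mathbf y}$ be a valuative point. After a twist of the tower, there is a Kummer extension $R$ of $R_{\mathbf y}$ with adapted coordinates such that the following hold.

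1. The group $\widetilde G$ of lifts of elements of $G_{\mathbf y}$, and each of its subgroups, satisfies the assumptions of Corollary {\rm\ref{corloc}}.

2. For every $n$, the twist $R^{(n)}$ is a Kummer extension of $R_{\mathbf y}^{(n)}$ with the same Galois group.
\end{lm}

\pf The point ${\mathbf y}$ defines a valuative point of each $Y_i$. Let $R_{{\mathbf y},i}\subset R_{\mathbf y}$ be its toric ring and $\Gamma_i\subset\Gamma$ its group. By log smoothness, the logarithmic cotangent space of $R_{{\mathbf y},i-1}$ injects into that of $R_{{\mathbf y},i}$. Hence so does the cotangent space of the closed stratum. Thus, at each step, either the rank of the group or the dimension of the stratum grows by one, and the other is unchanged. Let $I$ be the set of steps of the first kind.

Two flags in a vector space have a common adapted basis. So we may choose $\gamma_i\in\Gamma_i\otimes{\mathbb Q}$ for $i\in I$ such that every convex subspace of $\Gamma\otimes{\mathbb Q}$ is spanned by some of them. We scale $\gamma_i$ so that it generates the image of $\Gamma_i$ in $(\Gamma_i/\Gamma_{i-1})\otimes{\mathbb Q}$.

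By (\ref{eqfs}), a twist replaces $\Gamma_i$ by $\sum_{j\le i}p^{-n_j}\Gamma_j$. For large twists, the elements $p^{-n_j}\gamma_j$ with $j\in I$ and $j\le i$ form a ${\mathbb Z}_{(p)}$-basis of the localization of this group, by induction on $i$. So we may assume that the $\gamma_j$ with $j\le i$ form a basis of $\Gamma_i\otimes{\mathbb Z}_{(p)}$.

Choose $m$ prime to $p$ such that $\widetilde\Gamma=\bigoplus{\mathbb Z}\gamma_i/m$ contains $\Gamma$, and let $R$ be the Kummer extension with this group. For $i\in I$, let $z_i$ be a root of order prime to $p$ of an element of $R_{{\mathbf y},i}^{\circ\times}$, with value $\gamma_i/m$. For $i\notin I$, let $z_i\in R_{{\mathbf y},i}$ be a new parameter of the stratum. These coordinates are adapted. The ring $R_i$ is a Kummer extension of $R_{{\mathbf y},i}$, and is therefore stable under $\widetilde G$.

By neatness, $\widetilde G$ acts trivially on $R/\fn$, and the fixed locus of any element on $\Spec R_{{\mathbf y},i}$ is defined by monomials. Let $h\in\widetilde G$ have $p$-power order. On its fixed locus we have $h(a)/a=1$ for every monomial $a$. For a root $z$ of $a$ of order prime to $p$, the unit $h(z)/z$ lies in $1+\fm$, so it equals $1$ on the inverse image of this locus. Hence that inverse image is the fixed locus of $h$ on $\Spec R_i$. This proves assertion 1.

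The field $L_d^{(n)}$ is contained in the fraction field of $R^{(n)}$. It is purely inseparable of degree $p^{n_1+\cdots+n_d}$ over $L_d$, and this is also the degree of $R^{(n)}$ over $R$. The fraction field of $R$ is separable over $L_d$. Hence $R^{(n)}$ is the normalization of $R$ in ${\rm Frac}(R)\otimes_{L_d}L_d^{(n)}$, and assertion 2 follows.
\qed

\section{Clean models}

In \S3.1 we relate purity to the conditions of \cite{S}. We prove the existence of clean models in \S3.2 and the formula for the Euler number in \S3.3.

\subsection{A criterion for cleanliness}

Let $(X,U)$ be an snc pair with boundary $D=\bigcup D_i$, and let $\sR=\sum r_iD_i$ be an effective divisor with rational coefficients. Let $(X\times X)^{(\sR)}$ be the dilatation of the log product along $\sR$ in the diagonal \cite[\S2.3]{S}. Write $j$ for the open immersion of $U\times U$ into it. For a smooth sheaf $\cF$ on $U$, put ${\cal H}={\cal H}om({\rm pr}_2^*\cF,{\rm pr}_1^*\cF)$. The conditions of \cite[\S3.2]{S} are the following.
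\begin{itemize}
\item[(R)] The identity of $\cF$ extends to a section of $j_*{\cal H}$ along the diagonal.
\item[(C)] For each $i$ with $r_i>0$, the closure of the generic fiber of the dual support is finite over $D_i$ and does not meet the zero section.
\end{itemize}
By \cite[Lemma 2.3.11]{S}, the generic fiber in (C) consists of the refined Swan characters ${\rm rsw}\,\chi$. Here $\chi$ runs over the characters of the graded ramification group ${\rm Gr}^{r_i}_{\log}$ that occur in $\cF$ at the generic point of $D_i$. Following \cite[1.11]{AS2}, we say that $\cF$ is \emph{clean} if it is \'etale locally a direct sum of sheaves each of which satisfies (R) and (C) for some $\sR$.

Now let $(X,U)$ be a toroidal pair with a chart, and let $x_1,\ldots,x_d$ be the resulting coordinates. Let $V\to U$ be a finite \'etale Galois covering with group $G$ that trivializes $\cF$, and let $Y$ be the normalization of $X$ in $V$. Let $\rho$ be a function on $Y$ that is invertible on $V$ and has a $G$-stable divisor.

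We pull back the log product $(X\times X)^\sim$ to $Y$ by the second projection. The result is smooth over $Y$ and has a diagonal section. Near this section, the equations ${\rm pr}_1^*x_i=x_i\oplus\delta_i$ define relative \'etale coordinates $\delta_i$. Let $\DD$ be the dilatation of the section along $\rho=0$, obtained by adjoining $\xi_i=\delta_i/\rho$. It is smooth over $Y$ and has a zero section. Over $V$ it is $U\times V$, and over $\rho=0$ it is a vector bundle.

We say that $(\cF,\rho)$ is \emph{pure} at a closed point $y\in Y$ if the following conditions hold.
\begin{itemize}
\item[(a)] The sheaf ${\rm pr}_1^*\cF$ extends to a smooth sheaf $\widetilde\cF$ on a neighborhood in $\DD$ of the origin above $y$.
\item[(b)] If $\rho(y)=0$, then $\widetilde\cF$ has no non-zero section on the intersection of this neighborhood with the fiber $\DD_y$.
\end{itemize}

\begin{lm}\label{lmcrit}
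1. Purity is an open condition on $y$. It is preserved by pull-back to a log modification of $X$.

2. Assume that $(X,U)$ is an snc pair and that $(\cF,\rho)$ is pure at every closed point. Then $\cF$ satisfies {\rm (R)} and {\rm (C)} for the divisor $\sR$ whose pull-back is ${\rm div}\,\rho$.
\end{lm}

\pf A log modification is log \'etale. Hence the formation of $\DD$ near the zero section commutes with it, and purity is preserved. Condition (a) is clearly open, so we assume that it holds everywhere.

Over the locus where $(X,U)$ is an snc pair, $\DD$ is the normalization of $(X\times X)^{(\sR)}$ in $U\times V$. The zero section is the reduced inverse image of the diagonal. Since ${\rm pr}_2^*\cF$ is constant on $U\times V$, the pull-back of ${\cal H}$ extends to a smooth sheaf near the zero section. The identity is a $G$-invariant section of this sheaf over $V$, and it extends to $Y$ by normality. The sheaf $j_*{\cal H}$ is the $G$-invariant part of the direct image from $U\times V$. This proves (R) on that locus.

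In particular the ramification is bounded by $\sR+$ at the generic points of the boundary \cite[Lemma 2.3.2]{S}. Let $E$ be a component of the divisor $\rho=0$. On the geometric generic fiber of $\DD_E$, the sheaf $\widetilde\cF$ is a direct sum of the Artin-Schreier sheaves defined by the linear forms ${\rm rsw}\,\chi$. This is \cite[Theorem 1.3.3]{S}, together with the definition of ${\rm rsw}$; see also the proof of \cite[Proposition 1.4.2]{S}.

Take a finite normal covering $E'\to E$ such that these forms and this decomposition are defined over the function field of $E'$. The sheaf $\widetilde\cF$ is smooth near the zero section of $\DD_{E'}$. Hence the forms have no pole on $E'$, by \cite[Lemma 2.1.6]{S}. Since $\DD_{E'}$ is normal, the decomposition holds wherever $\widetilde\cF$ is defined.

Consequently, (b) at $y\in E$ says that none of the forms vanishes at a point of $E'$ above $y$. This is an open condition. The closure in (C) is the union of the images of the sections ${\rm rsw}\,\chi$ over $E'$, so we also obtain (C).
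\qed

\subsection{Existence of clean models}

\begin{thm}\label{thmA}
Let $X$ be a variety over $k$ and let $\cF$ be a smooth sheaf on a dense open subscheme $U$. Then there exist
\begin{itemize}
\item a dense open subscheme $U'\subset U$,
\item a normal variety $X'$ containing $U'$ as an open subscheme, and a projective morphism $X'\to X$ extending the inclusion of $U'$,
\item a finite open covering $X'=\bigcup_jX'_j$ and finite universal homeomorphisms $W_j\to X'_j$,
\end{itemize}
satisfying the following conditions.

{\rm (1)} The variety $W_j$, with the inverse image of $U'$, is a toroidal pair.

{\rm (2)} The sheaf $\cF$ is clean on every log modification of $W_j$ that is an snc pair.
\end{thm}

\pf By Chow's lemma we may assume that $X$ is projective. After shrinking $U$, we have an \'etale map $(x_1,\ldots,x_d):U\to{\mathbf A}^d_k$. Let $K$ be the function field of $X$ and let $L$ be a finite extension that trivializes $\cF$. We take a tower as in Proposition \ref{prtower}, with a map $Y\to X$ as in (\ref{eqmap}). Put $H={\rm Aut}(L_d/K)\subset G$.

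The field $L_d^H$ is purely inseparable over $K$. For each equivariant log modification $Y_\alpha$, there is therefore a normal projective model $X_\alpha$ of $K$ with a finite universal homeomorphism $Y_\alpha/H\to X_\alpha$. It is the normalization in $K$ of a Frobenius image of $Y_\alpha/H$, and it maps to $X$. The image $U'$ of $V$ in $X_\alpha$ is quasi-finite and birational over $U$. Hence it is an open subscheme of $U$. The sheaf $\cF$ on $U'$ corresponds to a $\Lambda[H]$-module $M$.

Call a point of $Y_\alpha$ \emph{good} if, for some $n$, its image in $Y_\alpha^{(n)}/H$ has an open neighborhood satisfying (1) and (2). The good points form an open subset.

For $\beta\ge\alpha$, the map $Y_\beta^{(n)}/H\to Y_\alpha^{(n)}/H$ is a log modification over the toroidal locus. To see this \'etale locally, replace the monomials that define the blow-up by their norms under the stabilizer. By neatness the norms are powers of these monomials up to units, so the normalized blow-up is unchanged. Hence the points above a good point are good.

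By Lemma \ref{lmcpt}, it now suffices to show that, for each valuative point ${\mathbf y}$, the point $y_\alpha$ is good for large $\alpha$. We can then take $X'=X_\alpha$.

We apply Lemma \ref{lmstr}, and then Corollary \ref{corloc} to the inverse image $\widetilde H\subset\widetilde G$ of $H\cap G_{\mathbf y}$. We obtain a twist $n$ and a Kummer extension $R$ of $R_{\mathbf y}^{(n)}$ such that $R^{\widetilde H}$ is toric and $M=M^P\oplus\bigoplus_\rho M_\rho$.

Let $x$ be the image of $y_\alpha$ in $Y_\alpha^{(n)}/H$. For large $\alpha$, the completed local ring at $x$ is $R_Q^{\widetilde H}$ for an arbitrarily large cone $Q$. Hence $Y_\alpha^{(n)}/H$ is toroidal near $x$. We also take $Q$ so large that each $\iota_\rho^*M_\rho$ extends to a smooth sheaf on $\Spec R_Q\pd\xi$.

Over a small \'etale neighborhood $X_1$ of $x$, we have a $\widetilde H$-covering $Y'\to X_1$ with a single point $y$ above $x$ and with $\hO_{Y',y}=R_Q$. It is a Kummer covering of an \'etale neighborhood of $y_\alpha$ in $Y_\alpha^{(n)}$. We may assume that the monomials $\rho$ are functions on $Y'$, and that the decomposition of $M$ is a decomposition of $\cF$ on $X_1$.

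The completion of $\DD$ along $\DD_y$ is given by $R_Q\pd\xi$. By excellence, normalization in the covering attached to ${\rm pr}_1^*M_\rho$ commutes with this completion. Hence $(M_\rho,\rho)$ is pure at $y$. After shrinking $X_1$, Lemma \ref{lmcrit} shows that $M_\rho$ satisfies (R) and (C) on every snc log modification of $X_1$.

The summand $M^P$ has monodromy of order prime to $p$. It satisfies (R) with $\sR=0$ by \cite[Corollary 2.3.3]{S}, and then (C) is empty. Since cleanliness is \'etale local, the image of $X_1$ is a neighborhood of $x$ satisfying (1) and (2).
\qed

\begin{cor}\label{corval}
Let $v$ be a valuation of the function field $K$ of $X$, trivial on $k$ and with a center on $X$. Then there is an snc pair $(X'',U'')$ with a morphism to $(X,U)$ such that the function field of $X''$ is a finite purely inseparable extension of $K$, the valuation $v$ has a center on $X''$, and $\cF$ is clean on $X''$.
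\end{cor}

\pf The valuation has a center on some $X'_j$. Take an snc log modification of $W_j$.
\qed

\subsection{Fixed divisors and the Euler number}

Let $G$ act neatly on $(Y,V)$ and let $\sigma\in G$. We define the ideal $I_\sigma$ of the \emph{logarithmic fixed locus} of $\sigma$. At a point fixed by $\sigma$, it is generated by the elements $\sigma(f)-f$ for all functions $f$ and $\sigma(a)/a-1$ for all monomials $a$. Elsewhere it is the unit ideal.

Locally $I_\sigma$ is the pull-back of the ideal of the log diagonal by the graph of $\sigma$. Hence it commutes with equivariant log modifications. If the $\omega(x_i)$ form a basis of the logarithmic differentials and $\sigma(x_i)=x_i\oplus c_i$, then $I_\sigma=(c_1,\ldots,c_d)$ near its zero locus.

Recall that an automorphism of an snc pair is \emph{admissible} if it sends each boundary component either to itself or to a disjoint component. In that case $I_\sigma$ defines the log fixed part of \cite[\S1.2]{KS}.

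\begin{thm}\label{thmB}
Let $\cF$ be a smooth sheaf on a variety $U$ of dimension $d$.

1. There exist a dense open subscheme $U'\subset U$, a projective snc pair $(Y,V)$, a finite group $H$ of admissible automorphisms acting freely on $V$, and a finite universal homeomorphism $V/H\to U'$, with the following properties. The sheaf $\cF$ is constant on $V$. For every $\sigma\ne1$ in $H$, the logarithmic fixed locus of $\sigma$ is a Cartier divisor $D_\sigma$ supported on the boundary.

2. Let $M$ be the $\Lambda[H]$-module corresponding to $\cF$, and let ${\cal T}$ be the logarithmic tangent bundle of $Y$. Then
\begin{equation}\label{eqchi}
\begin{split}
|H|\cdot\chi_c(U',\cF)={}&{\rm rank}\,\cF\cdot\deg c_d({\cal T})\\
&+\sum_\sigma{\rm Tr}^{\rm Br}(\sigma:M)\cdot\deg\bigl(c_d({\cal T})-c_d({\cal T}(-D_\sigma))\bigr).
\end{split}
\end{equation}
Here $\sigma$ runs over the non-trivial elements of $p$-power order, and ${\rm Tr}^{\rm Br}$ is the Brauer trace.
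\end{thm}

\pf 1. Take a tower, a subgroup $H$ and an open subscheme $U'$ as in the proof of Theorem \ref{thmA}. We show by induction on $d$ that, after a twist and an equivariant log modification, $I_\sigma$ is invertible for every $\sigma\ne1$ in $G$.

By induction we may assume that this holds on $S=Y_{d-1}$. We work in the completed local ring of $Y$ at a point of the logarithmic fixed locus of $\sigma$. The ideal $I_\sigma$ of $S$ is generated by an element $\mu$ that is a monomial or zero. Since $Y\to S$ is log smooth of relative dimension one, we have $I_\sigma=(\mu,c)$ for some $c$. If $\mu=0$, this ideal is already invertible.

Assume $\mu\ne0$, and let $\fp_1,\ldots,\fp_m$ be the minimal primes over $\mu$. They are generated by monomials. On a stratum fixed by $\sigma$, each $\sigma(a)/a$ is a constant root of unity. Hence the zero locus of $I_\sigma$ is a union of strata. It follows that the image of $c$ modulo $\fp_i$ is zero or a monomial. We write $c\in\mu_i+\fp_i$, where $\mu_i$ is zero or a monomial.

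We have $(\fp_1\cdots\fp_m)^e\subset(\mu)$, with $e$ and $m$ bounded independently of the point and of $\sigma$. Let $q$ be a power of $p$ with $q\ge em$ at all points. Consider the twist $Y\times_SS^{1/q}$. By (\ref{eqfs}), its ideal $I_\sigma$ is $(\mu^{1/q},c)$.

In the toric ring of this twist at a valuative point, each $\fp_i$ generates the ideal of a monomial $\tau_i$. Choose $i$ such that the value of $\tau_i$ is largest. Then $\mu$ divides $\tau_i^{em}$, so that $\mu^{1/q}$ divides $\tau_i$. Hence $I_\sigma$ generates the ideal $(\mu^{1/q},\mu_i)$, which is generated by one monomial. By Lemma \ref{lmcpt}, all the $I_\sigma$ with $\sigma\neq1$ are invertible on some equivariant log modification. This completes the induction.

A further equivariant log modification is an snc pair. The barycentric subdivision then makes the action admissible \cite[\S1.2]{KS}.

2. The left hand side of (\ref{eqchi}) is the sum of
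$${\rm Tr}^{\rm Br}(\sigma:M)\cdot{\rm Tr}(\sigma:H_c^*(V,{\mathbb Q}_\ell))$$
over all $\sigma\in H$ of $p$-power order \cite[\S4.2]{KS}. For $\sigma=1$, the second factor is $\deg c_d({\cal T})$. For $\sigma\ne1$, it is the intersection number of the graph of $\sigma$ with the log diagonal, by the Lefschetz formula of \cite[\S2.3]{KS}. These two subschemes meet in the Cartier divisor $D_\sigma$. By the excess intersection formula (cf.\ \cite[\S3.4]{KS}), the intersection number is the degree of
$$\{c({\cal T})(1+D_\sigma)^{-1}D_\sigma\}_{\dim0}=c_d({\cal T})-c_d({\cal T}(-D_\sigma)).$$
\qed

Each $D_\sigma$ is determined by the action of $\sigma$ on the discrete valuation rings at the generic points of the boundary. The complement $U\setminus U'$ has smaller dimension. Hence finitely many applications of (\ref{eqchi}) compute the Euler number of any constructible sheaf from ramification along divisors. For $d=1$, it is the Grothendieck-Ogg-Shafarevich formula.

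\end{document}
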